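\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SV}{\mathcal{V}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{defin}[theorem]{Definition}

\title{Genus One Fibred Calabi--Yaus, their Fourier--Mukai Partners,
and the Path between their Large Volume Limits}
\author{Claude}
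\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
R\o{}dland predicted that two Calabi--Yau threefolds which are not
birational can be different large volume limits of one K\"ahler moduli
space. In Bridgeland's formulation, the two limits should lie in the
same connected component of the space of stability conditions. We
prove this for every smooth threefold with a flat genus one fibration
over a smooth surface, and each of its flat Bridgeland--Maciocia
partners. The fibres may be singular or reducible. The result covers
C\u{a}ld\u{a}raru's non-birational Calabi--Yau pairs, which are the
pfaffian--grassmannian duality for $G(2,5)$ in a family. The main step
is an inequality which allows the fibres to shrink to any size while
the base stays large. R\o{}dland's own pair, coming from $G(2,7)$, has
no fibration and remains open.
\end{abstract}

\section{The Genus One Fibrations}

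We work over $\C$. Write $D(X)$ for the bounded derived category of
coherent sheaves; all functors are derived. Let $f:X\to S$ be a flat
morphism with connected fibres from a smooth projective threefold to a
smooth projective surface, and let $A$ be an ample class on $X$. A pure
one-dimensional sheaf is $A$-stable if each proper non-zero subsheaf
has smaller slope $\chi/(A\cdot\ch_2)$. When $K_X$ is trivial on the
curves in the fibres, Bridgeland and Maciocia \cite{BM} construct
Fourier--Mukai partners of $X$ as fine relative moduli spaces of such
sheaves. We use only the following properties.

\begin{defin}\label{def:partner}
A partner of $f$ is a smooth projective threefold $Y$, a flat morphism
$g:Y\to S$ with connected fibres, and an equivalence
$\Phi:D(Y)\to D(X)$ with kernel on $X\times_SY$, such that for some
ample $A$ every $\Phi(\SO_y)$ is an $A$-stable one-dimensional sheaf.
\end{defin}

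In particular $\Phi(F\otimes g^*G)\cong\Phi(F)\otimes f^*G$, naturally
in $F$ and $G$.

The main example is due to C\u{a}ld\u{a}raru \cite{Cal}. There $X$ is a
Calabi--Yau threefold over $\P^2$, whose fibres are cut out in $\P^4$
by the pfaffians of a skew-symmetric $5\times5$ matrix, and $X$ has a
partner which is not birational to it. On a smooth fibre, this is the
duality of R\o{}dland \cite{Rod} with $7$ replaced by $5$.

The K\"ahler moduli space of $X$ is expected to map to the quotient of
the space $\Stab(X)$ of stability conditions by autoequivalences and
scaling \cite{BrSp}. In Section~\ref{sec:lv} we single out the
component $\Stab^\circ(X)$ containing the large volume limit. Our goal,
reached in Theorem~\ref{thm:main}, is that $\Phi$ carries
$\Stab^\circ(Y)$ onto $\Stab^\circ(X)$. The difficulty is that $\Phi$
inverts the volume of the fibres. The large volume limit of $Y$ lies
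where the fibres of $X$ are very small, while the general constructions
of stability conditions on $X$ need them to be large.

\section{The Space of Stability Conditions}

Let $X$ be smooth and projective of dimension at most three, and let
$R(X)$ be its numerical Chow ring with complex coefficients. By hard
Lefschetz it is generated by the space $N^1(X)$ of divisor classes.
Every linear form on the numerical Grothendieck group is
\[
 Z_\gamma(E)=-\int_X\gamma\cdot\ch(E)
\]
for a unique $\gamma\in R(X)$.

Let $\Stab(X)$ be the space of numerical stability conditions
$\sigma=(Z,\SP)$ with the support property on the full numerical
lattice \cite{Br}. We write $\phi^\pm(E)$ for the extreme phases of the
Harder--Narasimhan (HN) factors of $E$, and $m(E)$ for its mass. The
distance $d(\sigma,\tau)$ is the supremum of
$|\phi_\sigma^\pm(E)-\phi_\tau^\pm(E)|$. For a linear form $U$, put
\[
 \|U\|_\sigma=\sup\{|U(E)|/|Z(E)| : E \text{ is $\sigma$-semistable}\}.
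\]
The support property says that this is always finite. We call $\sigma$
\emph{geometric} if all skyscraper sheaves $\SO_x$ are stable of phase
$1$. This is an open condition on the locus where $Z(\SO_x)$ is real,
since the class of a point is primitive \cite[Prop.~3.3]{BaM}.

Mass is additive on direct sums and subadditive on triangles
\cite{Ik}. Together with \cite[Thm.~7.1]{Br}, this shows that along a
path $\sigma_t$ the functions $\phi^\pm(E)$ and $\log m(E)$ vary with
speed at most a universal constant times $\|dZ_t/dt\|_{\sigma_t}$.

We use the deformation theorem in Bayer's form \cite[Thm.~1.2]{Ba}. Let
$Q$ be a real quadratic form which is non-negative on
$\sigma$-semistable objects. Then any path of central charges starting
at $Z$, whose kernels are all negative definite for $Q$, lifts to
$\Stab(X)$, and $Q$ remains non-negative on semistable objects.

Suppose that $\|U\|_\sigma\le r$ with $0<r<1$, and that
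$\|V\|_\sigma\le1$. Choose a euclidean norm on the lattice with
$|v|\le|Z(v)|$ on semistable classes. For small $\epsilon>0$, the form
\[
 Q=|Z|^2-r^{-1}|U|^2-(1-r-\epsilon)|V|^2-\epsilon|v|^2
\]
is non-negative on semistable objects. It is negative definite on
$\ker(Z+tU)$ for $0\le t\le1$, because $|Z|\le|U|$ there. So the segment
lifts. Along it, semistable objects satisfy $|U|^2\le r|Z|^2$ and
$(1-r)|V|^2\le|Z|^2$. We get:

\begin{prop}\label{prop:deform}
If $\|U\|_\sigma\le r<1$, the segment $Z+tU$, $0\le t\le1$, lifts to a
path $\sigma_t$ starting at $\sigma$. There is a constant $c_r$,
depending only on $r$, such that $\|V\|_{\sigma_t}\le c_r\|V\|_\sigma$
for all $V$, and $d(\sigma,\sigma_t)\le c_r\|U\|_\sigma$.
\end{prop}

We also need to recognize when two stability conditions
agree.\footnote{For $\SK=D(X)$, the next argument is that of Fu, Li and
Zhao \cite{FLZ}.} Let $\SK$ be a class of objects which is closed under
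shifts and under taking HN factors for both $\sigma$ and $\tau$. Assume
that on $\SK$ we have
\begin{equation}\label{eq:close}
 Z_\sigma=Z_\tau,\qquad \phi^+_\tau\le\phi^+_\sigma+1,\qquad
 \phi^+_\sigma\le\phi^+_\tau+1 .
\end{equation}
Let $E\in\SK$ be $\sigma$-semistable of phase $\phi$. Let
$G\to E\to E'$ split off its first $\tau$-factor, of phase $\psi$. The
map from $G$ to its last $\sigma$-factor is non-zero, so
(\ref{eq:close}) gives $\phi_\sigma^-(G)\ge\psi-1$. It also gives
$\phi^+_\sigma(E'[-1])<\psi$.

If $\psi>\phi$, it follows that $G\in\SP_\sigma[\psi-1,\psi)$. This is
impossible, as $Z(G)$ has phase $\psi$. Hence
$\phi^+_\tau\le\phi^+_\sigma$ on $\SK$, and by symmetry the two are
equal. Using maps to last factors again, so are $\phi_\tau^-$ and
$\phi^-_\sigma$.

\begin{prop}\label{prop:agree}
If (\ref{eq:close}) holds on such a class $\SK$, then $\sigma$ and
$\tau$ have the same semistable objects in $\SK$, with the same phases.
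\end{prop}

\section{The Uniqueness Criterion}

\begin{defin}
For a globally generated line bundle $L$, a stability condition
$\sigma$ is $L$-tame if $d(\sigma,\sigma\otimes L)<1$.
\end{defin}

By the Koszul complex of the sections of $L$, the object
$E\otimes L^{-1}$ is an iterated extension of objects
$E\otimes L^k[-k]$ with $k\ge0$. For $L$-tame $\sigma$, this gives the
first of the inequalities\footnote{Li \cite{Li,LiR} calls these the
Bayer property. Tameness is a variant of his restriction property.}
\begin{equation}\label{eq:bayer}
 \phi^+(E\otimes L^{-1})\le\phi^+(E),\qquad
 \phi^-(E\otimes L)\ge\phi^-(E),
\end{equation}
and the second follows by adjunction.

Tameness persists along a path $\sigma_t$ on which
$\|Z_t(-\otimes L^{-1})-Z_t\|_{\sigma_t}$ is small. Indeed,
Proposition~\ref{prop:deform} then gives $\sigma_t'$ within distance
$1/4$ of $\sigma_t$, having the central charge of $\sigma_t\otimes L$.
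If $d(\sigma_t,\sigma_t\otimes L)\le3/4$, then
$\sigma'_t=\sigma_t\otimes L$ by Proposition~\ref{prop:agree}. So the
continuous function $d(\sigma_t,\sigma_t\otimes L)$ takes no values in
$(1/4,3/4]$.

\begin{prop}\label{prop:persist}
There is a universal $\eta>0$ with the following property. If
$d(\sigma_0,\sigma_0\otimes L)\le1/2$, and
$\|Z_t(-\otimes L^{-1})-Z_t\|_{\sigma_t}\le\eta$ along a path
$\sigma_t$, then every $\sigma_t$ is $L$-tame.
\end{prop}

For the rest of this section, $g:Y\to S$ is any morphism from a smooth
projective threefold to a projective variety with fibres of dimension
at most one. Let $D$ be very ample on $S$, let $L=g^*D$, and let
$\sigma$ be $L$-tame. A section $s$ of $D$ gives natural maps
$s_E:E\to E\otimes L$. For a subspace $V\subset H^0(S,D)$, put
\[
 \SK_V=\{E\in D(Y): s_E=0\text{ for all }s\in V\}.
\]
These objects are supported over the base locus of $V$. If $V$ consists
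of the sections vanishing at $p\in S$, we write $\SK_p$.

The class $\SK_V$ is closed under HN factors and stable factors. To see
this, let $E'\to E\to E''$ be a triangle with $s_E=0$ and
$\phi^-(E')\ge\phi^+(E'')$. Then $s_{E'}$ lifts to a map
$E'\to E''\otimes L[-1]$, and $s_{E''}$ factors through a map
$E'[1]\to E''\otimes L$. Both maps vanish by tameness.

Assume also that $\sigma$ is geometric. Let $F\in\SK_p$ be stable with
phase in $(0,1]$, and not a skyscraper sheaf. By stability and Serre
duality, $\Hom(F,\SO_y[i])=0$ unless $0\le i\le2$. So $F$ is locally a
complex of free modules in degrees $-2,-1,0$. Its cohomology is
supported in codimension at least two, so it is a sheaf by the
acyclicity lemma. Hence every object of $\SK_p\cap\SP(0,1]$ is a sheaf.
For any $E\in\SK_p$, the filtration by the shifts of $\SP(0,1]$ is
therefore the filtration by cohomology sheaves. This proves:

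\begin{prop}\label{prop:fibre}
If $\sigma$ is $L$-tame, each $\SK_V$ is closed under HN factors and
stable factors. If $\sigma$ is also geometric, an object of $\SK_p$
lies in $\SP(0,1]$ exactly when it is a sheaf.
\end{prop}

Now let $\sigma$ and $\tau$ be geometric and $L$-tame, with the same
central charge. We show that they agree on $\SK_V$, by induction on the
codimension of $V$.\footnote{Hyperplane sections are also used by
Aravena, Liu and Tevelev \cite{ALT} to prove uniqueness of Gepner
points.} It is enough to check (\ref{eq:close}). In codimension at most
one, $\SK_V$ is zero or some $\SK_p$, and Proposition~\ref{prop:fibre}
applies.

Otherwise, let $E\in\SK_V$, and let $u:G\to E$ be its first
$\tau$-factor. Suppose that $G$ has phase $\psi>\phi^+_\sigma(E)+1$. Pick
a point $y$ in the support of $G$. As $V$ has codimension at least two,
some $s\notin V$ vanishes at $g(y)$.

The cone of $s:E\otimes L^{-1}\to E$ lies in $\SK_{V+\C s}$. By
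(\ref{eq:bayer}), its $\sigma$-phases are at most $\phi^+_\sigma(E)+1$,
and by induction so are its $\tau$-phases. Hence $u$ lifts to
$u':G\to E\otimes L^{-1}$. By (\ref{eq:bayer}) for $\tau$, the map
$u'\otimes L:G\otimes L\to E$ factors as $u\circ v$ for some
$v:G\otimes L\to G$. Thus $u=u\circ v\circ s_G$.

Composition with $u$ is injective on $\Hom(G,G)$, so $v\circ s_G$ is the
identity. But $s_G$ restricts to zero at $y$, where the derived fibre of
$G$ is non-zero. This contradiction, and the same argument with $\sigma$
and $\tau$ exchanged, give (\ref{eq:close}). For $V=0$ we obtain:

\begin{prop}\label{prop:unique}
Two geometric $g^*D$-tame stability conditions on $Y$ with the same
central charge are equal.
\end{prop}

\section{The Large Volume Component}\label{sec:lv}

We use Li's construction \cite{Li}, but let several volumes vary
independently. Let $C$ be an elliptic curve, and let $H_j$ be the class
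of a fibre of the $j$-th projection of $C^n$. On $C^n$, the support
property is taken with respect to the numbers $H_J\ch_{n-|J|}$, where
$H_J=\prod_{j\in J}H_j$. The following facts are collected in
\cite[\S2, \S5]{Li}, and go back to \cite{Liu,FLZ,LMPSZ}.
\begin{enumerate}
\item In any stability condition on $C^n$, the skyscraper sheaves are
stable of a common phase. This phase and the central charge determine
the stability condition.
\item There is a geometric stability condition with central charge
$Z_{\exp(-i\sum H_j)}$.
\item Twisting by a fibre of a projection satisfies (\ref{eq:bayer}).
\item Stability conditions are invariant under translations and
$\mathrm{Pic}^0$. Consequently, they induce stability conditions
through $[m]^*$ and $[m]_*$, where $[m]$ is multiplication by $m$ on a
factor.
\end{enumerate}

Let $\HH$ be the upper half-plane. For $z\in\HH^n$, let $\sigma_z$ be
the geometric stability condition with central charge
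$Z_{\exp(-\sum z_jH_j)}$. It exists near $(i,\ldots,i)$ by deformation.
A twist replaces $z_j$ by $z_j\pm1$. If $z'$ is obtained from $z$ by
multiplying $z_j$ by $m^2$, then $[m]^*$ induces $\sigma_z$ from
$\sigma_{z'}$ up to scale, and $[m]_*$ induces $\sigma_{z'}$ from
$\sigma_z$.

These operations are hyperbolic isometries, and generate a group with
dense orbits. So $\sigma_z$ exists, and is continuous, on all of
$\HH^n$. The bound
\begin{equation}\label{eq:abelian}
 \|Z_{H_J\exp(-\sum z_jH_j)}\|_{\sigma_z}\le K\prod_{j\in J}(\Im z_j)^{-1}
\end{equation}
holds near $(i,\ldots,i)$ by the support property. It is invariant under
the same operations, so it holds everywhere.

Let $\pi:C^N\to\P^N$ be the quotient by $(\Z/2)^N\rtimes S_N$. Li shows
that a stability condition which is invariant under this group and
satisfies (3) descends: an object is declared semistable when its
pull-back is \cite[\S\S3, 4, 6]{Li}. His proof filters the kernels of
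the functors $\pi^*\pi_*$, for the successive quotient maps, by graphs
of group elements twisted by anti-effective sums of fibres. These
filtrations are unaffected by taking the product with another variety.
We may therefore descend one block of factors at a time, provided $z$ is
constant on each block, invariance then following from (1).

After rescaling, we get stability conditions $\sigma_z$ on any product
$\Pi=\prod\P^{N_j}$, with central charge $Z_{\exp(-\sum z_jL_j)}$, where
the $L_j$ are the hyperplane classes. Twisting by $L_j$ adds $1$ to
$z_j$. So $d(\sigma_z,\sigma_z\otimes L_j)=O(1/\Im z_j)$ by
(\ref{eq:abelian}).

By a \emph{frame} on $X$ we mean finitely many morphisms
$X\to\P^{N_j}$, one of which is an embedding, whose hyperplane classes
$L_j$ span $N^1(X)$. It gives an embedding $\iota:X\to\Pi$. By Polishchuk
\cite[Cor.~2.2.2]{Po}, we get a stability condition on $X$ by testing
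semistability on $\iota_*E$, as soon as tensoring by $\iota_*\SO_X$ does
not decrease $\phi^-$.

On a smooth variety, a sheaf is a direct summand of any sufficiently
long truncation of a resolution. So $\iota_*\SO_X$ is a summand of an
iterated extension of $\SO$ and finitely many $M[i]$, with $M$ a line
bundle and $i\ge1$. The criterion therefore holds when all $\Im z_j$ are
large. A stable factor of $\SO_x$ becomes a zero-dimensional sheaf on
the abelian cover, so it is a zero-dimensional sheaf, and $\SO_x$ is
stable. The monomials $L^\alpha$ span $R(X)$, so (\ref{eq:abelian})
gives the full support property. To summarize:

\begin{prop}\label{prop:lv}
For each frame there are constants $a_0$ and $K$, and a continuous
family of geometric stability conditions $\sigma_z\in\Stab(X)$ defined
for $\Im z_j\ge a_0$. The central charge is $Z_{\gamma_z}$, where
$\gamma_z=(\td X/\td\Pi)\exp(-\sum z_jL_j)$, and
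\[
 \|Z_{\gamma_zL^\alpha}\|_{\sigma_z}\le K\prod_j(\Im z_j)^{-\alpha_j},
 \qquad
 d(\sigma_z,\sigma_z\otimes L_j)\le K/\Im z_j\le1/2 .
\]
\end{prop}

Let $X$ be a threefold, let $\omega=\sum a_jL_j$ with all $a_j>0$, and
let $\gamma\in R(X)$ have constant term $1$. Put $z_j=isa_j$. Then
$Z_{\gamma\exp(-is\omega)}-Z_{\gamma_z}$ has norm $O(1/s)$. For large
$s$, we may thus deform $\sigma_z$ to the central charge
$Z_{\gamma\exp(-is\omega)}$. The result is tame for a very ample $L_j$ by
Proposition~\ref{prop:persist}. It is geometric, because it agrees with
$\sigma_z$ on each $\SK_x$ by Proposition~\ref{prop:agree}; here we
apply the previous section to the identity map.

If we enlarge the frame, $\omega$ is still a strictly positive
combination of the hyperplane classes. By
Proposition~\ref{prop:unique}, the larger frame yields the same deformed
stability condition. Any two frames lie in a common one, so the
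following makes sense.

\begin{defin}
The large volume component $\Stab^\circ(X)$ is the connected component
of $\Stab(X)$ containing the $\sigma_z$ of all frames.
\end{defin}

Any ample $\omega$ is a strictly positive combination for some frame. So
for every ample $\omega$ and every $\gamma$ with constant term $1$, this
component contains a geometric stability condition with central charge
$Z_{\gamma\exp(-is\omega)}$ for all large $s$. One may take for $\gamma$
a $B$-field times $\sqrt{\td X}$ or the Gamma class.\footnote{For
threefolds with trivial canonical bundle, the existence of stability
conditions with the ordinary and $\sqrt{\td}$ charges is proved in
\cite{OA}.}

\section{The Fibration over a Large Base}\label{sec:base}

Return to a partner as in Definition~\ref{def:partner}. We fix the
volume of the fibres of $X$, and let that of $S$ go to infinity.

Choose very ample classes $L_j$ spanning $N^1(X)$ whose sum is a
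multiple of $A$, and rename this sum $A$. Choose very ample classes
$D_k$ spanning $N^1(S)$, and put $D=D_1$ and $H=\sum D_k$. We get
embeddings $X\subset\Pi=\prod\P^{N_j}$ and $S\subset\Pi'$, and a frame
$\iota:X\to\Pi\times\Pi'$. We omit pull-backs of classes from $S$ in the
notation.

Fix a rational $a\ge a_0$. Give $L_j$ the parameter $-(N_j+1)/2+ia$, and
give each $D_k$ the parameter $i\Omega$, where $\Omega$ is a large
rational number. Let $\sigma$, $\sigma_S$ and $\sigma_\Pi$ be the
resulting stability conditions on $X$, $S$ and $\Pi$. Note that
$\sigma_\Pi$ does not depend on $\Omega$.

Let $I_X\subset R(X)$ be the ideal generated by $N^1(S)$. For fixed
$\gamma\in R(X)$, Proposition~\ref{prop:lv} gives
\begin{equation}\label{eq:norms}
 \|Z_{\gamma\exp(-i\Omega H)}\|_\sigma=
 \begin{cases}O(1)&\text{always,}\\ O(1/\Omega)&\text{if }\gamma\in I_X.\end{cases}
\end{equation}

On sheaves supported on fibres, the central charge of $\sigma$ is
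$-\chi+iaA\cdot\ch_2$. The sheaf $\Phi(\SO_y)$ lies in $\SK_{g(y)}$. By
Proposition~\ref{prop:fibre}, a triangle violating its
$\sigma$-stability would be an exact sequence of sheaves violating its
$A$-stability. So all the $\Phi(\SO_y)$ are $\sigma$-stable, of a common
phase $\theta\in(0,1)$ which does not depend on $\Omega$.

We wish to pass from single fibres to families. The tool is
Proposition~\ref{prop:box} of the appendix: if $E$ on $\Pi$ and $G$ on
$\Pi'$ are semistable, then $E\boxtimes G$ is semistable of phase
$\phi(E)+\phi(G)-1$.

Let $\SV\in D(X)$ be such that every $\SV\otimes f^*\SO_p$ is an
iterated extension of sheaves $\Phi(\SO_y)$. Let $\SF$ be its direct
image on $\Pi\times S$, with derived fibres $\SF_p$. Then
$\SF_p\boxtimes\SO_p$ is semistable of phase $\theta$. Applying
Proposition~\ref{prop:box} to the HN factors of $\SF_p$, we see that
$\SF_p$ is $\sigma_\Pi$-semistable of phase $\theta$.

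Let $q:\Pi\times S\to\Pi$ be the projection. Abramovich and Polishchuk
\cite[Thm.~2.6.1, Prop.~3.3.2]{AP} show that if all fibres of $\SF$ lie
in the heart of a bounded noetherian t-structure, then so does
$q_*(\SF\otimes D^n)$ for $n\gg0$. The central charge of $\sigma_\Pi$ has
values in a lattice of $\Q(i)$, so $\SP(\alpha,\alpha+1]$ is noetherian
for a dense set of $\alpha$ \cite[Prop.~5.0.1]{AP}.

Fix $\epsilon>0$. Take one such $\alpha$ just below $\theta$, and one
just above $\theta-1$. We find that for $n\gg0$, the first of the objects
\begin{equation}\label{eq:pieces}
 E_n=q_*(\SF\otimes D^n),\qquad
 E_n'=q_*(\SF\otimes D^{-n}\otimes\omega_S[2])
\end{equation}
has all its phases within $\epsilon/2$ of $\theta$. The same holds for
the second. Indeed, it is the dual of $q_*(\SF^\vee\otimes D^n)$, and the
argument applies to $\SF^\vee$ with the dual stability condition.

Resolve the diagonal of $S$ by sums of powers of $D\boxtimes D$, and
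truncate. Twisting by $D^n\boxtimes D^{-n}$ does not change
$\SO_\Delta$. So $\SO_\Delta$ is a summand of a finite iterated
extension of objects $D^n\boxtimes D^b[i]$, with $i\ge0$ and all $n$ as
large as we please. Dualizing, it is also a summand of an extension of
objects $(D^{-n}\otimes\omega_S[2])\boxtimes D^{-b}[-i]$.

Hence, for any $G\in D(S)$, the object $\iota_*(\SV\otimes f^*G)$ is a
summand of an extension of objects of either one of the two kinds
\[
 E_n\boxtimes(G\otimes D^b)[i],\qquad
 E'_n\boxtimes(G\otimes D^{-b})[-i]\qquad(i\ge0).
\]
The finitely many $n$ and $b$ depend on neither $G$ nor $\Omega$, and
twisting by $D^{\pm b}$ moves phases by $O(1/\Omega)$. By
Proposition~\ref{prop:box}, the first kind bounds the phases from below
and the second from above:

\begin{prop}\label{prop:family}
Given $\SV$ as above and $\epsilon>0$, the following holds for
$\Omega\gg0$. For every $\sigma_S$-semistable $G$, all phases of
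$\SV\otimes f^*G$ are within $\epsilon$ of $\phi(G)+\theta-1$.
\end{prop}

We also need to control masses uniformly in $\Omega$. Twisting by
$L_1^{\pm1}$ moves $z$ along a path of bounded length, so it changes mass
by a bounded factor. The object $\SV^\vee$ is a summand of an extension
of shifts of powers of $L_1$. So tensoring by it increases mass by at
most a bounded factor.

The direct image under $\Pi\times\Pi'\to\Pi'$, pulled back to the abelian
cover of $\Pi'$, is a summand of the direct image under the
corresponding projection of abelian covers. The latter increases mass by
at most a bounded factor, by (\ref{eq:mass}) in the appendix. Therefore:

\begin{prop}\label{prop:mass}
There is a constant $K$, independent of $\Omega$, such that
$m_{\sigma_S}(f_*\sHom(\SV,E))\le K\,m_\sigma(E)$ for all $E\in D(X)$.
\end{prop}

\section{The Path from $X$ to $Y$}

Transport $\sigma$ to $Y$ by $\Phi$, and rescale it so that $\SO_y$ has
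central charge $-1$ and phase $1$. Call the result $\rho$; thus
$\phi_\rho(F)=\phi_\sigma(\Phi F)-\theta+1$. It is geometric, and
$d(\rho,\rho\otimes D)\le1/2$. We shall join $\rho$ to
$\Stab^\circ(Y)$.

The isomorphism $R(X)\to R(Y)$ given by composing linear forms with
$\Phi$ commutes with multiplication by $N^1(S)$. So (\ref{eq:norms})
holds for $\rho$, with the ideal $I_Y$ generated by $N^1(S)$. Also,
$Z_\rho=Z_{\gamma_1\exp(-i\Omega H)}$ for a class $\gamma_1$ which has
constant term $1$ and is independent of $\Omega$.

The ideal $I_Y$ contains all classes of degree at least two. In degree
three this is clear. For degree two, we apply the decomposition theorem
\cite{dCM} to $g_*\Q[3]$. As the fibres are connected curves, it takes
the form $\Q_S[3]\oplus\mathcal M\oplus\Q_S[1]$ with $\mathcal M$
perverse. Thus
\[
 H^2(Y,\Q)=g^*H^2(S,\Q)\oplus H^{-1}(S,\mathcal M)\oplus H^0(S,\Q),
\]
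and multiplication by $H$ is injective on the last two summands by hard
Lefschetz. Let $\Delta$ be a divisor class orthogonal to the degree two
part of $I_Y$. Then the curve class $\Delta H$ is numerically, hence
homologically, trivial. So $\Delta=g^*\delta$ for a divisor class
$\delta$ on $S$. Intersecting with $D_k$ and an ample class of $Y$ gives
$\delta D_k=0$ for all $k$, so $\delta=0$. This proves the claim. In
particular,
\[
 \gamma_1\equiv1-\beta\pmod{I_Y}
\]
for some complex divisor class $\beta$.

Choose very ample classes $L'_j$ spanning $N^1(Y)$. After replacing them
by multiples, a general $T\in|\sum L_j'|$ contains no component of a
fibre, and so is finite and flat over $S$. Use the frame $(L'_j,D_k)$ on
$Y$, with parameters $c_j+iu$ and $i\Omega$. For suitable $c_j\in\C$, and
a fixed large $u$, Proposition~\ref{prop:lv} gives
$\tau\in\Stab^\circ(Y)$ with
\[
 Z_\tau=Z_{\gamma_2\exp(-i\Omega H)},\qquad
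 \gamma_2\equiv1-\beta-iuT\pmod{I_Y},
\]
where $\gamma_2$ is independent of $\Omega$.

The difference between $Z_\tau$ and $Z_\rho$ is not small. To control it,
put
\[
 \Theta(F)=g_*\sHom(\SO_T,F),\qquad W(F)=Z_{\sigma_S}(\Theta F).
\]
By Grothendieck--Riemann--Roch, $W=Z_{\gamma_3\exp(-i\Omega H)}$ for a
fixed class $\gamma_3\equiv-T \pmod{I_Y}$. So (\ref{eq:norms}) gives
\begin{equation}\label{eq:match}
 \|Z_\tau-Z_\rho-iuW\|_\rho=O(1/\Omega).
\end{equation}

The functor $\Theta$ has left adjoint $G\mapsto\SO_T\otimes g^*G$ and
right adjoint $G\mapsto\SO_T\otimes\omega_g\otimes g^*G[1]$. Since $T$ is
finite and flat over $S$, Proposition~\ref{prop:family} applies to
$\SV=\Phi(\SO_T)$ and to $\SV=\Phi(\SO_T\otimes\omega_g)$. It says that,
up to $\epsilon$, the left adjoint preserves phases and the right adjoint
raises them by $1$. If $F$ is $\rho$-semistable of phase $\phi$,
adjunction gives
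\[
 \Theta F\in\SP_{\sigma_S}[\phi-1-\epsilon,\ \phi+\epsilon].
\]
By uniqueness of adjoints, $\Theta F\cong f_*\sHom(\Phi\SO_T,\Phi F)$. By
Proposition~\ref{prop:mass}, its mass is at most $K'|Z_\rho(F)|$, where
$K'$ is independent of $\epsilon$ and $\Omega$. Summing over its HN
factors, we arrive at the main inequality
\begin{equation}\label{eq:main}
 \Im\frac{W(F)}{Z_\rho(F)}\le K'\sin\pi\epsilon .
\end{equation}

Choose $\epsilon<1/2$ so small that $uK'\sin\pi\epsilon\le1/8$, and then
take $\Omega$ large. Put $V=Z_\tau-Z_\rho$. By (\ref{eq:norms}),
(\ref{eq:match}) and (\ref{eq:main}), there is $\lambda>0$, independent of
$\Omega$, such that on $\rho$-semistable objects
\[
 |V/Z_\rho|^2\le\lambda,\qquad \Re(V/Z_\rho)\ge-1/4 .
\]
It follows that $|V/Z_\rho-\lambda|^2\le\lambda^2+3\lambda/2$. Hence the
form $U=(V-\lambda Z_\rho)/(1+\lambda)$ satisfies $\|U\|_\rho\le r<1$, with
$r$ independent of $\Omega$. Proposition~\ref{prop:deform} gives a path
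$\rho_t$ from $\rho$, with central charges
\begin{equation}\label{eq:path}
 Z_t=(1-t)Z_\rho+\frac{t}{1+\lambda}Z_\tau,\qquad0\le t\le1 .
\end{equation}

It remains to identify the end point. By (\ref{eq:norms}) and the norm
estimate in Proposition~\ref{prop:deform}, we have
$\|Z_t(-\otimes D^{-1})-Z_t\|_{\rho_t}=O(1/\Omega)$, uniformly in $t$. So
for large $\Omega$, every $\rho_t$ is $D$-tame by
Proposition~\ref{prop:persist}.

Every $\rho_t$ is also geometric. If not, there is a first $t>0$ at which
this fails. There every $\SO_y$ is still semistable of phase $1$. Let $F$
be a stable factor of $\SO_y$; it lies in $\SK_{g(y)}$. For $t'$ slightly
less than $t$, it is $\rho_{t'}$-stable with phase near $1$. By
Proposition~\ref{prop:fibre}, either $F$ or $F[-1]$ is a sheaf.

On a one-dimensional sheaf in $\SK_{g(y)}$ we have $\Im Z_\rho\ge0$ by
Proposition~\ref{prop:fibre}, and $\Im Z_\tau>0$ since the $L_j'$ are
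ample. So $\Im Z_t>0$ on such a sheaf. As $Z_t(F)$ is real and negative,
$F$ must be a zero-dimensional sheaf. The lengths of the factors add up
to $1$, so $\SO_y$ is stable after all.

Thus $\rho_1$ and $\tau$ are both geometric and $D$-tame, and their central
charges differ by the positive factor $1+\lambda$. By
Proposition~\ref{prop:unique}, they agree up to this rescaling. We have
proved:

\begin{theorem}\label{thm:main}
Let $f:X\to S$ be a flat morphism with connected fibres from a smooth
projective threefold to a smooth projective surface. Let $(Y,g,\Phi)$ be a
partner of $f$ in the sense of Definition~\ref{def:partner}. Then
\[
 \Phi\bigl(\Stab^\circ(Y)\bigr)=\Stab^\circ(X).
\]
More precisely, the large volume regions of $X$ and $Y$ are joined by the
lift of a straight segment of central charges, along which all the
sheaves $\Phi(\SO_y)$ are stable.

In particular, C\u{a}ld\u{a}raru's Calabi--Yau threefolds, though not
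birational, are large volume limits of one connected component of the
space of stability conditions.
\end{theorem}

\section{Comments on the Results}

We know of no earlier pair of non-birational Calabi--Yau threefolds whose
large volume limits have been joined in $\Stab$. The closest results are
of three kinds. Maciocia and Piyaratne \cite{MP} compare stability
conditions under Fourier--Mukai transforms of abelian threefolds. Toda
\cite{To} studies Calabi--Yau fibrations, for the category of objects
supported on a fibre. Lo \cite{Lo} treats Weierstrass threefolds, using
limits of tilt stability. Theorem~\ref{thm:main} concerns Bridgeland
stability conditions on the whole derived category, with the full support
property. Taking $Y=X$, it also shows that every autoequivalence as in
Definition~\ref{def:partner} preserves $\Stab^\circ(X)$.

No Bogomolov--Gieseker inequality for $\ch_3$ is assumed. Its place is
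taken by (\ref{eq:main}). What matters is that the error in this
inequality tends to zero with $1/\Omega$, while the volume $a$ of the
fibres stays fixed.

The result falls short of the full picture in two ways. First, the path
(\ref{eq:path}) is a straight segment, and we do not claim that its
central charges are periods of a mirror. Second, the proof needs fibres of
dimension one, so that the phases of $\Theta F$ fill little more than a
half-plane. R\o{}dland's threefolds have Picard number one and no
fibration. They are derived equivalent \cite{BC,Ku}. Donovan \cite{Do} has
constructed the expected monodromy action on their derived category, and
asks to recover it from stability conditions. For them, we leave open the
expected statement:

\begin{conj}
The pfaffian--grassmannian equivalence for $G(2,7)$ identifies the large
volume components of the two threefolds.
\end{conj}

\appendix

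\section{Products of Semistable Objects}

We work on products of copies of the elliptic curve $C$, with the stability
conditions of Section~\ref{sec:lv}. Write such a product as $M\times C$.
Fix the parameters on $M$, and let the parameter $w\in\HH$ of the last
factor vary. The central charge of $\sigma_w$ is then
\[
 Z_w(F)=p(F)+q(F)w .
\]
We begin with three observations.

First, for $e\in C$, direct image by $i_e:M\to M\times C$ preserves and
detects semistability, with the same phases. For large $\Im w$, this
follows from Polishchuk's criterion and fact (1). For any other $w$ it
follows by applying $[m]_*$ on the last factor, since
$[m]_*i_{e*}=i_{me*}$.

Second, let $\Gamma$ be a composite of twists and Poincar\'e transforms on
the last factor. It acts on $(p,q)$ through $SL_2(\Z)$, and every element
occurs. By fact (1), there is a corresponding M\"obius transformation
$\mu$ such that $F$ is $\sigma_w$-semistable exactly when $\Gamma F$ is
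$\sigma_{\mu w}$-semistable. Central charges change by a constant factor
and phases by a constant summand. By the first observation, these
constants can be computed on a fibre $\{x\}\times C$, so they do not depend
on $M$.

This gives the mass bound used in Section~\ref{sec:base}. The direct image
$\mathrm{pr}_{M*}F$ is the restriction of the Poincar\'e transform $\hat F$
to $M\times\{0\}$. Its image under $i_{0*}$ is the cone of
$\hat F\otimes\SO(-M\times\{0\})\to\hat F$. By (\ref{eq:abelian}), moving
$w$ along a fixed path changes mass by a bounded factor, whatever the other
parameters are. Hence
\begin{equation}\label{eq:mass}
 m(\mathrm{pr}_{M*}F)\le K(w)\,m(F),
\end{equation}
with $K(w)$ independent of the parameters on $M$.

Third, semistable objects satisfy\footnote{An inequality of this shape is
part of Liu's construction \cite{Liu}. We include a proof in our
normalization.}
\[
 Q(F):=\Im\bigl(p(F)\overline{q(F)}\bigr)\ge0 .
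\]
To see this, let $F$ be $\sigma_w$-semistable with $q\ne0$, and let
$\zeta=-p/q$. For large $\Im w$, the stability condition is
$\SO(2e)$-tame. Then $Z_{w-2}(F)/Z_w(F)=1-2/(w-\zeta)$ lies in the closed
upper half-plane by (\ref{eq:bayer}). This says that $\Im\zeta\le\Im w$.
Applying $[m]^*$, we get the same for all $w$. Applying $\Gamma$, we get
$\Im\mu\zeta\le\Im\mu w$ for all $\mu\in SL_2(\Z)$. The open horodiscs at
rational points whose boundaries pass through $w$ cover
$\HH\setminus\{w\}$. So $\zeta\notin\HH$, which means that $Q(F)\ge0$.

The hermitian form $Q$ on $\C^2$ has signature $(1,1)$ and is negative on
$\ker Z_w$. Let $F_k$ be the stable factors of a semistable $F$. Their
vectors $(p,q)$ can be written $\lambda_k(v+n_k)$, with $\lambda_k>0$,
$n_k\in\ker Z_w$, and a fixed $v$ orthogonal to $\ker Z_w$. By
Cauchy--Schwarz their real pairings are non-negative, and vanish only for
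proportional vectors. If the vectors are all proportional, $F$ remains
semistable near $w$. If not, $Q(F_k)<Q(F)$ for every $k$.

Now take all fixed parameters in $\Q(i)$. Let $E$ be semistable of phase
$\theta$ on $C^n$. We claim that for semistable $G$ on $C^l$ and $F$ on
$C^{n+l}$,
\begin{equation}\label{eq:box}
 h:=\phi(F)-\phi(G)-\theta+1>0\quad\Longrightarrow\quad
 \Hom(F,E\boxtimes G)=0 .
\end{equation}
For $l=0$ this is clear, and we proceed by induction, letting the last
parameter $w$ range over all of $\HH$. The values of $Q$ are discrete. So if
there is a counterexample $(F,G,w)$, there is one with $Q(F)+Q(G)$ minimal.

The central charges of $F$ and $G$ have no zeros in $\HH$. Hence $h$
continues to a bounded harmonic function on $\HH$. It extends continuously
to $\R\cup\{\infty\}$, except at the at most two points where one of these
central charges vanishes; at $\infty$ this means $q=0$. Let $B$ be the
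component of $\{h>0\}$ containing $w$.

The subset of $B$ on which $F$ and $G$ are both semistable, with the
continued phases, is closed. It is also open. Otherwise we could replace
$F$ or $G$ by a stable factor, keeping the $\Hom$ non-zero and decreasing
$Q$. So $F$ and $G$ are semistable on all of $B$.

By the maximum principle, $B$ has a non-exceptional boundary point in
$\R\cup\{\infty\}$ at which $h>0$. Then $B$ contains a half-disc about this
point, so we may take the point rational. Any $\Gamma$ commutes with
$E\boxtimes-$ and preserves $h$, so we may take the point to be $\infty$.
Now $q(F)$ and $q(G)$ are non-zero, and $F$ and $G$ are semistable whenever
$|w|$ is large.

Work at $w=i$. Let $\Delta_1$ and $\Delta_2$ be effective divisors of degree
$k\gg0$ on $C$, whose sum is reduced and contains a given point $e$. The
objects $F(\Delta_2)$ and $F(-\Delta_1)[1]$ are semistable, and their phases
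have a common limit $\alpha$ as $k\to\infty$. Let $F_e$ be the derived
restriction of $F$ to the fibre over $e$. Then $i_{e*}F_e$ is a summand of
the cone of $F(-\Delta_1)\to F(\Delta_2)$. So $F_e$ is semistable of phase
$\alpha$, for every $e$.

In the same way, every $G_e$ is semistable of a phase $\alpha'$, where
$\alpha-\alpha'-\theta+1=h(\infty)>0$. By induction,
$\Hom(F_e,E\boxtimes G_e[j])=0$ for $j\le0$. Hence the direct image on $C$ of
$\sHom(F,E\boxtimes G)$ lies in positive degrees, and
$\Hom(F,E\boxtimes G)=0$. This contradiction proves (\ref{eq:box}).

The same argument with $-h$ shows that $\Hom(E\boxtimes G,F)=0$ when $h<0$.
So $E\boxtimes G$ is semistable. On products of projective spaces,
semistability is tested on the abelian cover, and we conclude:

\begin{prop}\label{prop:box}
Let $\Pi$ and $\Pi'$ be products of projective spaces, and let $z$ and $z'$
be parameters in $\Q(i)\cap\HH$. If $E$ is $\sigma_z$-semistable and $G$ is
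$\sigma_{z'}$-semistable, then $E\boxtimes G$ is
$\sigma_{(z,z')}$-semistable of phase $\phi(E)+\phi(G)-1$.
\end{prop}

\raggedright
\end{document}
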